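# Higher-Order Weak Approximation of Diffusions by Discrete Noise: Self-Smoothing, Edgeworth Expansion, and a Bracket Criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many methods for computing the law of a diffusion replace Brownian increments by random variables with finitely many values. Examples are the Euler scheme with random signs, simplified Taylor schemes, and cubature on Wiener space. Their orders of convergence are classical for smooth test functions. For distribution functions, the higher-order theory requires increments with a density component, and the binomial model shows that the error can otherwise be of order $n^{-1/2}$. This paper proves that the nonlinear terms of the scheme remove this lattice effect under a single condition: the commutators of the driving vector fields span the space at the starting point. Under this condition, the characteristic function of the scheme is superpolynomially small at all polynomial frequencies. We deduce Edgeworth expansions of every order, uniformly over convex sets, and a local limit theorem at every polynomial scale. In particular, the Euler scheme with random signs has weak order one for distribution functions, and Richardson extrapolation is valid for them. For analytic hypoelliptic equations driven by one Brownian motion, the condition cannot be weakened.

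## 1 Introduction

### 1.1 Background

Expectations of functions of a diffusion are needed in option pricing, molecular dynamics, filtering and the numerical analysis of parabolic equations. Since only the law of the process matters, the Brownian increments may be replaced by simpler variables with matching moments. This is the basis of binomial trees [5, 22], simplified weak schemes [8] and cubature on Wiener space [12, 13].

The function of interest is often discontinuous, as for a digital payoff or a quantile. Bally and Talay [2] proved that the Euler scheme with Gaussian increments keeps weak order one for such functions. Their argument integrates by parts against the density of the increments. It has remained open, to our knowledge, for which equations the same conclusion holds when the increments are coin tosses. It does not hold for all equations, since for Brownian motion the scheme is a simple random walk with atoms of size $n^{-1/2}$.

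### 1.2 Overview

Let $\bar X_n$ be the terminal value of a scheme with $n$ steps of size $h=\delta^2$. Informally, a short run of steps moves a point by

$$
\underbrace{\delta\cdot(\text{sum of the increments})}_{\text{confined to a lattice}}\;+\;\underbrace{\delta^2\cdot(\text{brackets})+\delta^3\cdot(\text{longer brackets})+\cdots}_{\text{sensitive to the order of the increments}},
$$

apart from terms that do not depend on the order. Rearranging the run leaves the first term fixed. If we condition on everything except which of two arrangements occurs in each of many runs, the bracket terms become approximately a sum of independent variables. This sum smooths the lattice.

The idea comes from Xie and Zhang [23]. They showed that the second-order term of an eigenvector statistic, conditionally on the variables in its first-order term, supplies the smoothing usually obtained from Cramér's condition. We apply this mechanism at every order of the expansion. An algebraic lemma shows that if brackets of length at least two span the space, then so do brackets of arbitrarily large length. Consequently, one condition gives

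$$
\mathbb P(\bar X_n\in A)=\mathbb P(X_T\in A)+\sum_{j=1}^{N-1}h^{j/2}\int_Ap_j+O(h^{N/2})
$$

for every $N$, uniformly over convex sets $A$.

For a scalar analytic equation $dX=b\,dt+\sigma\,dW$ with $\sigma(x_0)\ne0$, the outcome is a dichotomy. The Euler scheme with random signs has Kolmogorov error $O(1/n)$ unless $b/\sigma-\sigma'/2$ is constant. In that case, which includes the Black–Scholes model, the error is at least $cn^{-1/2}$.

### 1.3 Related work

Talay and Tubaro [21] expanded the weak error for smooth test functions. Bally and Talay [2] treated bounded measurable functions for Gaussian increments under a uniform Hörmander condition. Konakov and Mammen [10] obtained Edgeworth expansions for Markov chains whose innovations have smooth densities. The closest results for general schemes are those of Bally and Rey [1] and Rey [19]. They prove total variation bounds when the law of the increments dominates a multiple of Lebesgue measure on a ball. All of these results for nonsmooth functions exclude finitely supported increments.

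For finitely supported increments, Kusuoka [12] and Lyons and Victoir [13] obtain high orders for Lipschitz functions by refining the time grid near the terminal time. On a uniform grid their bound is $O(n^{-1/2})$. The oscillating errors of the binomial model are analysed in [5, 22]. For linear statistics, Klartag and Sodin [7] showed that generic weights improve the Berry–Esseen rate to $1/n$. We know of no earlier rate better than $n^{-1/2}$ for distribution functions of a general nonlinear diffusion approximated with discrete noise.

Several ingredients are borrowed.

- Self-smoothing is due to Zhang and Xia [24] for network moments and to [23] for eigenvectors.
- Exchanging pieces of a word to obtain Fourier decay from commutators was used by Diaconis and Hough [4] and Hough [6] for random walks on nilpotent groups.
- The words in Lemma C.2 follow the semigroup identities of Neumann and Taylor [15].
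- Lemma B.4 is a discrete form of Norris's lemma [16].
- Lemma D.1 belongs to the line of characteristic function estimates for $U$-statistics in [3].

### 1.4 Organization

Section 2 describes the schemes and assumptions. Section 3 states the self-smoothing theorem and outlines its proof. Section 4 gives the Edgeworth expansion, its consequences and the converse. Section 5 discusses limitations. All proofs are in the Supplement.

### 1.5 Notations

For vector fields, $[V,U]:=(\nabla U)V-(\nabla V)U$. The pullback by a diffeomorphism $u$ is $u^*U:=(\nabla u)^{-1}U\circ u$, so $(v\circ u)^*=u^*v^*$. We write $|\theta|_{\mathbb T}$ for the distance from $\theta$ to $2\pi\mathbb Z$, $\|\cdot\|_p$ for the $L^p$ norm, and $\operatorname{osc}$ for maximum minus minimum.

Positive constants $c,C$ may change from line to line and never depend on $n$ or on the frequency $\lambda$. An event holds *with high probability* (w.h.p.) if it fails with probability at most $C_Dn^{-D}$ for every $D$. Such statements are uniform in their parameters, so polynomially many of them can be imposed at once.

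## 2 Model setup

Consider the Itô equation in $\mathbb R^d$

$$
dX_t=b(X_t)\,dt+\sum_{i=1}^mV_i(X_t)\,dW^i_t,\qquad X_0=x_0,\quad 0\le t\le T,
$$

with Stratonovich drift $V_0:=b-\frac12\sum_i(\nabla V_i)V_i$. Put $h=T/n$ and $\delta=\sqrt h$. Let $Z,Z_1,Z_2,\dots$ be i.i.d. *letters* from a finite set, each letter having positive probability. The scheme is

$$
\bar X_0=x_0,\qquad \bar X_{k+1}=\Phi_{Z_{k+1}}(\bar X_k,\delta).
$$

**Assumption 1.** We have $\Phi_z(x,\delta)=x+\delta\Psi_z(x,\delta)$, where $\Psi_z$ is smooth on $\mathbb R^d\times[0,\delta_0]$. Every partial derivative of $\Psi_z$ involving at least one derivative in $x$ is bounded.

**Assumption 2.** There are vectors $\xi(z)\in\mathbb R^m$ such that $\Psi_z(\cdot,0)=V^z:=\sum_i\xi^i(z)V_i$. The law of $\xi(Z)$ is symmetric with identity covariance. The fields $b^z:=\partial_\delta\Psi_z(\cdot,0)$ satisfy $\mathbb Eb^Z=b$.

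Apart from symmetry, these are the usual regularity and consistency requirements. They imply that $b,V_1,\dots,V_m$ have bounded derivatives of all positive orders. Throughout, $n$ is large enough that $\delta\le\delta_0$.

**Example (Schemes).** The Euler scheme $\Phi_z=x+\delta V^z+\delta^2b$, with $\xi(Z)$ uniform on $\{\pm1\}^m$, satisfies both assumptions whenever the coefficients have bounded derivatives. If the coefficients are also bounded, the same is true of the simplified second-order Taylor scheme [8, Section 14.2]. It is then also true of any cubature formula [13] of degree at least three whose paths have symmetrically distributed endpoints.

Let $\mathfrak g$ be the real Lie algebra generated by $V_0,\dots,V_m$. Put $\mathfrak g_1=\mathfrak g$ and $\mathfrak g_{s+1}=[\mathfrak g,\mathfrak g_s]$, and let $\mathfrak g_s(x)=\{V(x):V\in\mathfrak g_s\}$.

**Assumption 3.** $\mathfrak g_2(x_0)=\mathbb R^d$.

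Hörmander's condition asks that $V_1(x_0),\dots,V_m(x_0)$ and $\mathfrak g_2(x_0)$ together span $\mathbb R^d$. Assumption 3 asks that the brackets do so alone. It involves only the starting point, and it allows a degenerate diffusion matrix.

**Example (Scalar equations).** Let $d=m=1$ and $V_1=\sigma$ with $\sigma(x_0)\ne0$. Then $V_0=\mu V_1$ near $x_0$, where $\mu=b/\sigma-\sigma'/2$. The $j$-fold bracket of $V_0$ with $V_1$ is $(V_1^j\mu)V_1$. Hence Assumption 3 holds if $\mu^{(j)}(x_0)\ne0$ for some $j\ge1$.

**Example (Langevin dynamics).** Let $dq=p\,dt$ and $dp=-(\nabla H(q)+\gamma_0p)\,dt+dW$. Then $[V_i,V_0]=\partial_{q_i}-\gamma_0\partial_{p_i}$ and $[[V_i,V_0],V_0]=-\sum_j(\partial_i\partial_jH)\partial_{p_j}-\gamma_0[V_i,V_0]$. Hence Assumption 3 holds if $\nabla^2H(q_0)$ is invertible.

## 3 Self-smoothing at all polynomial frequencies

### 3.1 Main result

Write $\varphi_n(\lambda)=\mathbb Ee^{\mathrm i\langle\lambda,\bar X_n\rangle}$. For the simple random walk, $|\varphi_n|$ returns to $1$ at frequencies of order $\sqrt n$. Assumption 3 excludes every such return at a polynomial frequency.

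**Theorem 3.1.** *Suppose Assumptions 1–3 hold. For all $\kappa,R,D>0$ there is $C$ such that*

$$
|\varphi_n(\lambda)|\le Cn^{-D}\qquad\text{whenever } n^\kappa\le|\lambda|\le n^R .
$$

**Remark (Intuition).** For the scalar Euler scheme, exchanging two adjacent opposite signs moves the trajectory by about $2\delta^3[V_0,V_1]$. This is much smaller than the lattice spacing $2\delta$. Exchanging longer words produces displacements of arbitrarily high order in $\delta$. For each $\lambda$ we use displacements of size roughly $1/|\lambda|$.

### 3.2 Proof architecture

Choose $r$ so that $|\lambda|\delta^r$ is within a fractional power of $\delta$ of $1$. Section C constructs pairs of words $w,w'$ whose maps differ by $\delta^rU$ to leading order, with $U$ an iterated bracket.

Replacing $w$ by $w'$ at time $k$ changes the phase $\langle\lambda,\bar X_n\rangle$ by an amount that varies slowly with $k$. If this amount is not nearly constant in $k$, it must spend a long time away from $2\pi\mathbb Z$. A Norris-type lemma deduces that it is not nearly constant from the nondegeneracy of longer brackets of $U$.

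A bracket with the drift raises the order by two, so order $r$ may be skipped. This already happens for the Ornstein–Uhlenbeck process at $r=2$. We then exchange two words of order $r-1$ that lie far apart. The leading part of the resulting phase is odd in the intervening increments. Reflecting those increments cancels it and exposes the drift bracket.

Finally, Lemma D.1 shows that many independent exchanges with phases away from $2\pi\mathbb Z$ force $\varphi_n(\lambda)$ to be small, despite their nonlinear interaction.

## 4 Applications

### 4.1 Edgeworth expansion

For a bounded function $f$, let $\omega_f(x,\eta)$ be the supremum minus the infimum of $f$ on the open ball $B(x,\eta)$.

**Theorem 4.1.** *Suppose Assumptions 1–3 hold. There are Schwartz functions $p_0,p_1,\dots$, where $p_0$ is the density of $X_T$, with the following property. For all $N\ge1$ and $R>0$ there is $C$ such that every bounded Borel function $f$ satisfies*

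$$
\Big|\mathbb Ef(\bar X_n)-\sum_{j<N}h^{j/2}\int fp_j\Big|\le Ch^{N/2}\|f\|_\infty+C\int\frac{\omega_f(x,n^{-R})}{(1+|x|)^R}\,dx .
$$

*For the Euler scheme, $p_j=0$ for odd $j$.*

The last term cannot be omitted, because $\bar X_n$ takes finitely many values. Since $R$ is arbitrary, it is negligible for bounded Hölder functions and for indicators of regular sets.

**Corollary 4.2.** *Under Assumptions 1–3, for every $N$,*

$$
\sup_{A\text{ convex}}\Big|\mathbb P(\bar X_n\in A)-\sum_{j<N}h^{j/2}\int_Ap_j\Big|=O(h^{N/2}).
$$

*If $A$ is a ball of radius $\eta\ge n^{-R}$, with $R$ fixed, the error is $O(h^{N/2}\eta^d)$, uniformly in the centre and in $\eta$.*

### 4.2 Weak order and extrapolation

**Corollary 4.3.** *Suppose Assumptions 1–3 hold, and let $s$ be a positive integer. If $\mathbb Ef(\bar X_n)-\mathbb Ef(X_T)=O(h^{s/2})$ for each $f\in C_c^\infty$, then*

$$
\sup_{A\text{ convex}}|\mathbb P(\bar X_n\in A)-\mathbb P(X_T\in A)|=O(h^{s/2}).
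$$

*For the Euler scheme this distance is $O(1/n)$. Moreover, if $\bar X^{(n)}$ denotes the terminal value of the Euler scheme with $n$ steps, then*

$$
\sup_{A\text{ convex}}\big|2\mathbb P(\bar X^{(2n)}\in A)-\mathbb P(\bar X^{(n)}\in A)-\mathbb P(X_T\in A)\big|=O(n^{-2}).
$$

Thus the higher-order and cubature schemes of Section 2 retain their full order for digital payoffs, on a uniform time grid.

### 4.3 Necessity of the bracket condition

**Theorem 4.4.** *Let $m=1$, let $b$ and $V_1$ be real analytic with bounded derivatives, and use the Euler scheme with random signs. Suppose Hörmander's condition holds at $x_0$ but Assumption 3 fails. Then there are a ball $O\ni x_0$ and a function $\phi$, smooth with nonvanishing gradient near $\overline O$, such that the following holds. For every sufficiently small $T$, and for every $T$ if $d=1$, there is $c>0$ such that for all large $n$,*

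$$
\sup_{a\in\mathbb R}\big|\mathbb P(\bar X_n\in O,\ \phi(\bar X_n)\le a)-\mathbb P(X_T\in O,\ \phi(X_T)\le a)\big|\ge cn^{-1/2}.
$$

The conclusion of Theorem 4.1 would give $O(1/n)$ for these sets, so it fails. When $d=1$ the sets are intervals. Together with the scalar example of Section 2, this proves the dichotomy stated in Section 1.2.

## 5 Discussion

The lattice error of the binomial model reflects commutativity of the driving fields. Once their brackets span the space, finitely supported increments achieve the same orders for distribution functions as for smooth functions.

Three limitations remain. First, symmetry of the increments is used to construct words with zero sum and in the reflection argument. We have not treated asymmetric laws. Second, necessity is proved only for one driving Brownian motion. With several, arithmetic relations among commuting directions should also matter. Third, the constants are not explicit. They must deteriorate near the commutative case, so the theorems do not predict how large $n$ must be before the improved rate is visible.

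# Supplement

## A Overview of the Supplement

Section B collects estimates on the discrete flow. Section C contains the algebra. Section D proves Theorem 3.1, Section E proves Theorem 4.1 and its corollaries, and Section F proves Theorem 4.4.

In Sections B–E we rescale time so that $T=1$ and $\delta=n^{-1/2}$. We take $n$ large enough that every $\Phi_z=\Phi_z(\cdot,\delta)$ is a diffeomorphism.

## B Auxiliary Results

For a word $w=z_1\cdots z_l$, put $\Phi_w=\Phi_{z_l}\circ\cdots\circ\Phi_{z_1}$, $\xi(w)=\sum_j\xi(z_j)$ and $V^w=\sum_jV^{z_j}$. Let

$$
F_{k,l}=\Phi_{Z_{k+1}\cdots Z_l},\qquad J_k=\nabla F_{0,k}(x_0),\qquad \mathcal G_k=\sigma(Z_1,\dots,Z_k).
$$

By symmetry there is a coupling $(Z,Z^*)$ of two copies of $Z$ with $\xi(Z^*)=-\xi(Z)$.

For a random smooth function $F$, write $F=\mathcal O(a)$ if for each $k\ge0$ there is $M$ such that

$$
\Big\|\sup_x(1+|x|)^{-M}|\nabla^kF(x)|\Big\|_p\le C_{k,p}\,a\qquad\text{for all }p<\infty.
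$$

For a random variable, $\mathcal O(a)$ means that every $L^p$ norm is $O(a)$. Such a variable is w.h.p. at most $n^\gamma a$, for each fixed $\gamma>0$.

Suppose $F=\mathcal O(a)$, $G=\mathcal O(a')$ with $a'\le1$, and $H=\mathcal O(1)$. The chain rule and Hölder's inequality give

$$
FG=\mathcal O(aa'),\qquad F\circ H=\mathcal O(a),\qquad F\circ(H+G)-F\circ H=\mathcal O(aa').
$$

No independence is needed. Below, *field* means a deterministic vector field whose derivatives of every order $k\geq 0$ grow at most polynomially.

**Lemma B.1.** *With $t=(l-k)/n$, we have $F_{k,l}-\mathrm{id}=\mathcal O(t^{1/2})$ and $(\nabla F_{k,l})^{-1}=\mathcal O(1)$. Consequently $F_{k,l}^*U-U=\mathcal O(t^{1/2})$ for every $U=\mathcal O(1)$.*

*Proof.* Fix $x$. The position, each of its derivatives in $x$, and the inverse Jacobian obey recursions in $l$. Each increment is $\delta$ times a martingale difference plus $\delta^2$ times a remainder, because $\mathbb EV^Z=0$. By Assumption 1, both parts are bounded linearly in the unknown, plus a polynomial in the derivatives of lower order.

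Burkholder's inequality, the discrete Gronwall lemma and induction on the order give $L^p$ bounds $C_p(1+|x|)$. Inserting these into the recursions gives $C_p(1+|x|)t^{1/2}$ for $F_{k,l}-\mathrm{id}$ and its derivatives. Sobolev's inequality on unit balls, summed with a polynomial weight, converts the pointwise bounds into the stated ones. ∎

Put $\Omega^z=b^z-\frac12(\nabla V^z)V^z$, so that $\mathbb E\Omega^Z=V_0$. For a field $U$ define

$$
\widetilde U:=[V_0,U]+\tfrac12\sum_{i=1}^m[V_i,[V_i,U]].
$$

The *children* of $U$ are $[V_1,U],\dots,[V_m,U]$ and $\widetilde U$. A *descendant* is obtained by passing to a child one or more times.

**Lemma B.2.** *Let $y$ be a word of $L\le n$ i.i.d. letters and let $t=L/n$. For a field $U$,*

$$
\Phi_y^*U-U=\delta[V^y,U]+\mathcal R,
$$

*where, for some $M$ and all $p$,*

$$
\|\mathcal R(x)\|_p\le C_pt(1+|x|)^M,\qquad |\mathbb E\mathcal R(x)-t\widetilde U(x)|\le Ct^{3/2}(1+|x|)^M .
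$$

*Proof.* Up to order $\delta^2$, the map $\Phi_z$ agrees with the time-one flow of $\delta V^z+\delta^2\Omega^z$. Hence

$$
\Phi_z^*U=U+\delta[V^z,U]+\delta^2U^z+\mathcal O(\delta^3),\qquad U^z:=[\Omega^z,U]+\tfrac12[V^z,[V^z,U]],
$$

and $\mathbb EU^Z=\widetilde U$. Let $u_j$ be the map of the first $j$ letters of $y$. Telescoping gives

$$
\mathcal R=\delta\sum_{j<L}(u_j^*-1)[V^{y_{j+1}},U]+\delta^2\sum_{j<L}u_j^*U^{y_{j+1}}+\mathcal O(L\delta^3).
$$

The first sum is a martingale. By Lemma B.1 and Burkholder's inequality, the first term has size $\delta\sqrt L\,t^{1/2}=t$. The second term has size $t$, and its mean is $t\widetilde U$ up to an error of size $t^{3/2}$. Finally, $L\delta^3\le t^{3/2}$. ∎

**Lemma B.3.** *Let $(\mathcal H_j)$ be a filtration. Let $A_j\in\mathcal H_{j-1}$ and $B_j\in\mathcal H_j$ satisfy $\mathbb P(B_j\mid\mathcal H_{j-1})\ge\varpi$ on $A_j$. The probability that at least $L$ of the $A_j$ occur, but fewer than $\varpi L/2$ of the $A_j\cap B_j$ occur, is at most $e^{-\varpi L/8}$.*

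*Proof.* The successes at the first $L$ indices where $A_j$ occurs can be coupled to dominate independent Bernoulli$(\varpi)$ trials. Apply Chernoff's bound. ∎

Fix $\gamma>0$ and a deterministic vector $q$ with $|q|\le n^\gamma$. Define the adapted processes

$$
Y_k(U)=\langle q,J_k^{-1}U(\bar X_k)\rangle,\qquad N_k=|q|\,|J_k^{-1}|\,(1+|\bar X_k|)^M,
$$

where $M$ is large enough for the finitely many fields in use. For $k\le l$,

$$
Y_l(U)-Y_k(U)=\langle q,J_k^{-1}(F_{k,l}^*U-U)(\bar X_k)\rangle.
$$

Lemma B.1 therefore shows that, w.h.p., for all $k,l\le n$,

$$
N_k\le n^{2\gamma},\qquad |Y_l(U)-Y_k(U)|\le|q|\,n^{\gamma/4}(|l-k|/n)^{1/2}.\tag{B.1}
$$

**Lemma B.4.** *Let $2\gamma\le a\le1/100$, let $I\subset[0,n]$ be a deterministic integer interval of length at least $n^{1-a}$, and let $U'$ be a child of $U$. Then, w.h.p.,*

$$
\max_{k\in I}|Y_k(U')|\ge n^{-a}\quad\Longrightarrow\quad\operatorname*{osc}_{k\in I}Y_k(U)\ge n^{-42a}.
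$$

*Proof.* Cut $I$ into blocks of length $L=\lceil n^{1-40a}\rceil$, discarding a remainder, and put $t=L/n$. Call a block starting at $k$ eligible if $|Y_k(U')|\ge n^{-a}/2$ and $N_k\le n^a$. Under the premise and (B.1), these inequalities hold on a subinterval of length $n^{1-5a}$. So at least $cn^{35a}$ blocks are eligible.

Condition on $\mathcal G_k$ for an eligible block, and put $\zeta=Y_{k+L}(U)-Y_k(U)$. Lemma B.2 gives $\|\zeta\|_3\le Cn^at^{1/2}$. If $U'=\widetilde U$, it also gives

$$
|\mathbb E\zeta|\ge t\big(n^{-a}/2-Cn^at^{1/2}\big).
$$

If $U'=[V_i,U]$, the Marcinkiewicz–Zygmund inequality for the linear term gives

$$
\mathbb E|\zeta|\ge cn^{-a}t^{1/2}-Cn^at.
$$

In both cases $\mathbb E|\zeta|\ge cn^{-a}t$. By Hölder's inequality,

$$
\mathbb P\big(|\zeta|\ge\tfrac12\mathbb E|\zeta|\big)\ge\Big(\frac{\mathbb E|\zeta|}{2\|\zeta\|_3}\Big)^{3/2}\ge cn^{-33a}.
$$

By Lemma B.3, w.h.p. the premise forces some block to have $|\zeta|\ge cn^{-41a}$. ∎

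## C Technical Tools From Lie Theory

**Lemma C.1.** *Under Assumption 3, $\mathfrak g_s(x_0)=\mathbb R^d$ for every $s$.*

*Proof.* The elements of $\mathfrak g$ that vanish at $x_0$ form a subalgebra $\mathfrak h$. Assumption 3 gives $\mathfrak g=\mathfrak h+\mathfrak g_2$. Decompose each entry of a bracket of $s$ elements in this way. Modulo $\mathfrak g_{s+1}$, the bracket equals the bracket of the $\mathfrak h$-components. Thus $\mathfrak g_s\subset\mathfrak h+\mathfrak g_{s+1}$, and so $\mathfrak g_s(x_0)=\mathfrak g_{s+1}(x_0)$. ∎

A pair $(w,w')$ of distinct words of equal length *realizes the field $U$ at order $s$* if

$$
g:=\Phi_w^{-1}\circ\Phi_{w'}=\mathrm{id}+\delta^sU+\mathcal O(\delta^{s+1}).
$$

Appending the same word to $w$ and $w'$ does not change $g$. By symmetry of the increments, we may therefore arrange that $\xi(w)=0$. Let $\mathcal L_s$ be the real span of the fields realized at order $s$.

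For any word $y$, writing $u=\Phi_{wy}$, we have

$$
\Phi_{wyw'}=\Phi_w\circ g\circ u,\qquad \Phi_{w'yw}=\Phi_w\circ u\circ g.\tag{C.1}
$$

With $\check u=u-\mathrm{id}$ and $\check g=g-\mathrm{id}$, we also have

$$
u\circ g-g\circ u=(\check u\circ g-\check u)-(\check g\circ u-\check g).\tag{C.2}
$$

**Lemma C.2.** *We have $V_1,\dots,V_m\in\mathcal L_1$. If $U\in\mathcal L_s$, then $[V_i,U]\in\mathcal L_{s+1}$ for $1\le i\le m$, and $\widetilde U\in\mathcal L_{s+2}$.*

*Proof.* Two letters $z,z^*$ with opposite $\xi$ realize $-2V^z$ at order one. The vectors $\xi(z)$ span $\mathbb R^m$, which proves the first claim.

By linearity, assume that $(w,w')$ realizes $U$ at order $s$. If $u=\mathrm{id}+\delta^jA+\mathcal O(\delta^{j+1})$, then (C.1) and (C.2) show that $(wyw',w'yw)$ realizes $-[A,U]$ at order $s+j$.

For $j=1$ we have $A=V^w+V^y$. Compare the empty word $y$ with $y=z$. This gives $[V^z,U]\in\mathcal L_{s+1}$, and hence $[V_i,U]\in\mathcal L_{s+1}$. By the Jacobi identity, $[[V_i,V_l],U]\in\mathcal L_{s+2}$ for $i,l\ge1$.

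Now choose $y$ so that $wy=z_1\cdots z_L$ has zero sum. Direct expansion shows that we may take $j=2$ and

$$
A=\sum_k\Omega^{z_k}+\tfrac12\sum_{k<l}[V^{z_k},V^{z_l}].
$$

Hence $[\sum_k\Omega^{z_k},U]\in\mathcal L_{s+2}$. Comparing $y$ with $yzz^*$ gives $[\Omega^z+\Omega^{z^*},U]\in\mathcal L_{s+2}$. Averaging over the coupling $(Z,Z^*)$ gives $[V_0,U]\in\mathcal L_{s+2}$, and therefore $\widetilde U\in\mathcal L_{s+2}$. ∎

**Lemma C.3.** *Fix $r\ge1$. There is a finite list of pairs $(w,w')$, all with $\xi(w)=0$, of two kinds. A "short" pair realizes a field at order $r$. A "long" pair realizes a field at order $r-1$, and there are none if $r=1$. There are also finitely many fields spanning $\mathbb R^d$ at $x_0$, each of which is*

1. *a descendant of a field realized by a short pair, or*
2. *$\widetilde U$ or a descendant of $\widetilde U$, where $U$ is realized by a long pair.*

*Proof.* Give $V_1,\dots,V_m$ weight one. Let the step $U\mapsto[V_i,U]$ add weight one and the step $U\mapsto\widetilde U$ add weight two. By Lemma C.2, a field of weight $s$ lies in $\mathcal L_s$.

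The space $\mathfrak g_{r+1}$ is spanned by right-nested brackets of at least $r+1$ generators. By antisymmetry, the innermost generator can be taken different from $V_0$. Since $[V_0,U]=\widetilde U-\frac12\sum_i[V_i,[V_i,U]]$, these brackets are combinations of fields of weight at least $r+1$.

The chain of steps leading to such a field either passes through weight $r$ or jumps from $r-1$ to $r+1$. Expand its member of weight $r$, or $r-1$ respectively, as a combination of realized fields. All steps are linear, so $\mathfrak g_{r+1}$ lies in the span of fields of types 1 and 2. Lemma C.1 lets us choose finitely many that span at $x_0$. ∎

## D Proof of Theorem 3.1

### D.1 A conditional smoothing lemma

Put $\Theta=\langle\lambda,\bar X_n\rangle$, with $|\lambda|\ge1$. Fix disjoint deterministic blocks of consecutive letters, indexed by $j$, and assign to each a pair from Lemma C.3. Define an involution $\iota_j$ on block $j$ and a size $a_j$ as follows.

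- For a short pair, the block has length $|w|$, and $\iota_j$ exchanges $w$ and $w'$. Put $a_j=\delta^r$.
- For a long pair, the block has length $\ell+2|w|$, and $\iota_j$ exchanges $wyw'$ and $w'yw$ for every word $y$ of length $\ell$. Put $a_j=\delta^r\sqrt\ell$.

All other words are fixed by $\iota_j$. Write $\Delta_jF=F\circ\iota_j-F$ and $\Delta_S=\prod_{j\in S}\Delta_j$.

Applying $\iota_j$ changes the map of the block by $\mathcal O(a_j)$. For long blocks this follows from (C.1), (C.2) and $\check u=\mathcal O(\delta\sqrt\ell)$.

For each $j\in S$, interpolate linearly between the two maps of block $j$. Then $\Delta_S\Theta$ is the integral over $[0,1]^S$ of the mixed derivative of a composition of $2|S|+1$ maps, each of which is $\mathcal O(1)$. Differentiation in the $j$th parameter contributes a factor $\mathcal O(a_j)$. Hence

$$
\|\Delta_S\Theta\|_p\le C_{p,|S|}\,|\lambda|\prod_{j\in S}a_j.\tag{D.1}
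$$

**Lemma D.1.** *Suppose that, for some fixed $\nu>0$,*

$$
\beta^2:=|\lambda|\sum_ja_j^2\le Cn^{-\nu},\qquad\text{and}\qquad\sum_j|\Delta_j\Theta|_{\mathbb T}^2\ge n^{\nu/3}\quad\text{w.h.p.}
$$

*Then $|\mathbb Ee^{\mathrm i\Theta}|\le C_Dn^{-D}$ for every $D$.*

*Proof.* Let $\mathcal F$ be generated by the letters outside the blocks and by the $\iota_j$-orbit of the word in each block. Given $\mathcal F$, the word in block $j$ is selected by a variable $\epsilon_j\in\{0,1\}$. These variables are independent, and both values have probability at least $c$. For an orbit with one element, let $\epsilon_j$ be an auxiliary fair coin.

Let $\partial_jF=F|_{\epsilon_j=1}-F|_{\epsilon_j=0}$, so that $\partial_S\Theta=\pm\Delta_S\Theta$. Define

$$
\theta_j=\mathbb E[\partial_j\Theta\mid\mathcal F],\qquad Q=\Theta-\sum_j\theta_j\epsilon_j,\qquad \beta_j=|\lambda|^{1/2}a_j .
$$

Reveal the coins one at a time. Burkholder's inequality and (D.1) give, for $p\ge2$,

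$$
\|\partial_jQ\|_p=\|\partial_j\Theta-\theta_j\|_p\le C\Big(\sum_{l\ne j}\|\partial_l\partial_j\Theta\|_p^2\Big)^{1/2}\le C\beta\beta_j.\tag{D.2}
$$

Together with (D.1) and $|\lambda|\ge1$, this gives $\|\partial_SQ\|_p\le C\prod_{j\in S}\beta_j$ for every nonempty $S$ of bounded size. The same bound holds after prescribing boundedly many coins, since this changes the law by a bounded density.

Let $G=e^{\mathrm iQ}$. Extend $Q$ multilinearly in the coins indexed by $S$, and write $\partial_SG$ as the integral of a mixed derivative. That derivative is a sum over partitions of $S$ of products of derivatives of $Q$, times a factor of modulus one. Hölder's inequality gives

$$
\|\partial_SG\|_2\le C\prod_{j\in S}\beta_j .
$$

Take the Hoeffding decomposition $G=\sum_SG_S$ conditionally on $\mathcal F$. By orthogonality,

$$
\Big\|\sum_{|S|>N}G_S\Big\|_2^2\le\sum_{|S|=N+1}\|\partial_SG\|_2^2\le C_N\beta^{2N+2}.
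$$

Each $G_S$ depends only on the coins in $S$ and satisfies $|G_S|\le2^{|S|}$. Also $|\mathbb E[e^{\mathrm i\theta_j\epsilon_j}\mid\mathcal F]|\le e^{-c|\theta_j|_{\mathbb T}^2}$. Therefore

$$
|\mathbb Ee^{\mathrm i\Theta}|\le C_N\beta^{N+1}+C_Nn^N\,\mathbb E\exp\Big(-c\sum_j|\theta_j|_{\mathbb T}^2\Big).
$$

By (D.2), $\sum_j|\theta_j-\partial_j\Theta|^2=\mathcal O(\beta^4)$, which is w.h.p. at most one. The triangle inequality in $\ell^2$ then gives $\sum_j|\theta_j|_{\mathbb T}^2\ge n^{\nu/3}/2$ w.h.p. Take $N$ large. ∎

### D.2 Choice of the blocks

Let $n^\kappa\le|\lambda|\le n^R$ and $\nu=\min(\kappa/4,1/100)$. Let $r\ge1$ be the least integer such that

$$
K:=|\lambda|\delta^r\le n^{1/8}.
$$

Only finitely many $r$ occur, so we may fix $r$. If $r\ge2$ then $K>n^{-3/8}$. If $r=1$ then $K\ge n^{\kappa-1/2}$. Put $K_-=\min(K,1)$ and $K_+=\max(K,1)$. For $r\ge2$, set

$$
\ell=\big\lfloor n^{-\nu}/(K\delta)\big\rfloor\in[n^{1/3},n^{7/8}],\qquad \tau=K\delta\ell\in[n^{-\nu}/2,n^{-\nu}].
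$$

Let $\gamma\in(0,\nu/2)$ be a small constant, chosen in Section D.3. Divide $[0,n^{1-\gamma}]$ into equal intervals, one for each pair of Lemma C.3. Spread evenly over the interval of a pair

$$
M_1=\lfloor n^\nu K_+^2K_-^{-2}\rfloor\ \text{ blocks if the pair is short},\qquad M_2=\lfloor n^{3\nu}\rfloor\ \text{ blocks if it is long}.
$$

The blocks fit, since their total length is $O(n^{1-\nu})$.

We check the first hypothesis of Lemma D.1. A short pair contributes $K\delta^rM_1$ to $\beta^2$. This is at most

$$
n^{\nu-\kappa}\ \ (K\le1,\ r=1),\qquad n^{\nu-5/8}\ \ (K\le1,\ r\ge2),\qquad n^{\nu-1/8}\ \ (K\ge1).
$$

A long pair contributes $\delta^{r-1}\tau M_2\le n^{2\nu-1/2}$. Thus $\beta^2\le Cn^{-\nu}$.

Call a short block *forward* if it contains $w$, and a long block *forward* if it contains a word $wyw'$. Suppose block $j$ begins with letter $Z_{k+1}$ and its pair realizes $U$. For $q\in\mathbb R^d$ define

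$$
\psi_j(q)=\begin{cases}
K\langle q,J_k^{-1}U(\bar X_k)\rangle&\text{for a forward short block},\\[2pt]
K\delta^{-1}\langle q,J_k^{-1}(U-\Phi_y^*U)(\bar X_k)\rangle&\text{for a forward long block},\\[2pt]
0&\text{otherwise}.
\end{cases}
$$

**Lemma D.2.** *Let $q_n=J_n^{\mathsf T}\lambda/|\lambda|$. Then $\sum_{j\text{ forward}}|\Delta_j\Theta-\psi_j(q_n)|^2\le1$ w.h.p.*

*Proof.* Note that $\nabla F_{k,n}(\bar X_k)=J_nJ_k^{-1}$. For a forward short block,

$$
\Delta_j\Theta=\langle\lambda,F_{k,n}(g(\bar X_k))-F_{k,n}(\bar X_k)\rangle=\psi_j(q_n)+\mathcal O(K\delta).
$$

For a forward long block we have $r\ge2$, $a_j\le\delta$, $\check g=\mathcal O(\delta^{r-1})$ and $\check u=\mathcal O(\delta\sqrt\ell)$. Taylor's formula gives

$$
u\circ g-g\circ u=(\nabla u)(\check g-u^*\check g)+\mathcal O(\delta a_j),\qquad \check g-u^*\check g=\mathcal O(a_j).
$$

By (C.1), the two terminal values are $H(g(u(\bar X_k)))$ and $H(u(g(\bar X_k)))$ for a map $H=\mathcal O(1)$. Along the first trajectory, $J_nJ_k^{-1}=\nabla H\,\nabla g\,\nabla u$, with $\nabla g=I+\mathcal O(\delta)$. Hence

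$$
\Delta_j\Theta=\langle\lambda,J_nJ_k^{-1}(\check g-u^*\check g)(\bar X_k)\rangle+\mathcal O(|\lambda|\delta a_j).
$$

Now $\check g=\delta^{r-1}U+\mathcal O(\delta^r)$, and $\Phi_w=\mathrm{id}+\mathcal O(\delta^2)$ because $\xi(w)=0$. By Lemma B.1,

$$
\check g-u^*\check g=\delta^{r-1}(U-\Phi_y^*U)+\mathcal O(\delta a_j).
$$

Thus $\Delta_j\Theta=\psi_j(q_n)+\mathcal O(K\delta\sqrt\ell)$.

The squared errors sum to $\mathcal O(M_1K^2\delta^2)=\mathcal O(n^{\nu-1/2})$ over the short blocks. They sum to $\mathcal O(M_2\tau^2/\ell)=\mathcal O(n^{\nu-1/3})$ over the long blocks. ∎

### D.3 The phases avoid the lattice

**Lemma D.3.** *If $\gamma$ is small enough, then for each deterministic $q$ with $n^{-\gamma}\le|q|\le n^\gamma$,*

$$
\sum_j|\psi_j(q)|_{\mathbb T}^2\ge n^{\nu/2}\quad\text{w.h.p., uniformly in }q.
$$

*Proof.* One of the spanning fields $U'$ of Lemma C.3 satisfies $|\langle q,U'(x_0)\rangle|\ge c|q|$. By (B.1), w.h.p. $|Y_k(U')|\ge n^{-2\gamma}$ for all $k\le n^{1-\gamma}$.

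Let $U$ be the realized field from which $U'$ is obtained, and let $I$ be the interval of its pair. Apply Lemma B.4 on $I$ backwards along the chain from $U'$. There is a constant $C_1\ge2$, independent of $\gamma$, such that with $a=C_1\gamma$ we have, w.h.p.,

$$
\operatorname*{osc}_{k\in I}Y_k(U)\ge n^{-a}\ \text{ if the pair is short},\qquad \max_{k\in I}|Y_k(\widetilde U)|\ge n^{-a}\ \text{ if it is long}.
$$

Choose $\gamma$ so that $a\le\nu/30$.

**Case 1: the pair is short.** Put $\vartheta_k=KY_k(U)$ and $\rho=K_-n^{-a}/4$. By (B.1), consecutive values of $\vartheta_k$ differ by less than one. If all values on $I$ were within $\rho$ of $2\pi\mathbb Z$, they would be within $\rho$ of a single lattice point. This is impossible, since their oscillation is at least $4\rho$.

So $|\vartheta_{k_0}|_{\mathbb T}>\rho$ for some $k_0\in I$. By (B.1),

$$
|\vartheta_k|_{\mathbb T}\ge\rho/2\qquad\text{for } |k-k_0|\le n^{1-5a}K_+^{-2}.
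$$

This window contains the starting points of at least $n^{\nu-6a}K_-^{-2}$ consecutive blocks of $I$. By Chernoff's bound and a union bound, w.h.p. every run of at least $n^{\nu/2}$ consecutive blocks has a proportion at least $c$ of forward blocks. Hence

$$
\sum_j|\psi_j(q)|_{\mathbb T}^2\ge cn^{\nu-6a}K_-^{-2}\rho^2\ge cn^{\nu-8a}.
$$

**Case 2: the pair is long.** Call a block of $I$ starting at $k$ eligible if $|Y_k(\widetilde U)|\ge n^{-a}/2$ and $N_k\le n^a$. By (B.1), w.h.p. at least $n^{3\nu-6a}$ blocks are eligible.

Condition on $\mathcal G_k$ for an eligible block. It is forward with probability at least $c$, independently of its middle word $y$. Let $\psi(y)$ be the value of $\psi_j(q)$ in that event. Couple $y$ letter by letter with a word $y^*$ of the same law, so that $\xi(y^*)=-\xi(y)$.

In $\zeta=\psi(y)+\psi(y^*)$, the linear terms of Lemma B.2 cancel. Here $t=\ell/n\le n^{-1/8}$ and $K\delta^{-1}t=\tau$. The lemma therefore gives

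$$
|\mathbb E\zeta|\ge\tau n^{-a}/2,\qquad\|\zeta\|_2\le C\tau n^a .
$$

By Cauchy–Schwarz, $\mathbb P(|\zeta|\ge\tau n^{-a}/4)\ge cn^{-4a}$. By Markov's inequality, $\mathbb P(|\zeta|>1)\le Cn^{2a-2\nu}$, which is of smaller order.

When $|\zeta|\le1$, we have $|\zeta|\le|\psi(y)|_{\mathbb T}+|\psi(y^*)|_{\mathbb T}$. Since $y$ and $y^*$ have the same law, it follows that

$$
\mathbb P\big(|\psi_j(q)|_{\mathbb T}\ge\tau n^{-a}/8\ \big|\ \mathcal G_k\big)\ge cn^{-4a}.
$$

Lemma B.3 now gives, w.h.p.,

$$
\sum_j|\psi_j(q)|_{\mathbb T}^2\ge cn^{3\nu-10a}\tau^2n^{-2a}\ge cn^{\nu-12a}.
$$

In both cases the lower bound exceeds $n^{\nu/2}$ for large $n$. ∎

### D.4 Finishing the proof

The vector $q_n$ is not adapted, so we approximate it by deterministic vectors. Take an $n^{-10}$-net of $\{n^{-\gamma}\le|q|\le n^\gamma\}$ of polynomial cardinality. Lemma D.3 holds w.h.p. at all points of the net simultaneously.

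By Lemma B.1, w.h.p. $q_n$ lies in this shell, and every linear map $q\mapsto\psi_j(q)$ has norm at most $n$. Replace $q_n$ by the nearest point of the net and apply Lemma D.2. The triangle inequality in $\ell^2$ yields

$$
\Big(\sum_j|\Delta_j\Theta|_{\mathbb T}^2\Big)^{1/2}\ge n^{\nu/4}-2\qquad\text{w.h.p.}
$$

Both hypotheses of Lemma D.1 hold, and Theorem 3.1 follows. ∎

## E Proofs of Theorem 4.1 and Corollaries 4.2 and 4.3

We first record the expansion of Talay and Tubaro [21] with explicit dependence on the frequency.

**Lemma E.1.** *There are continuous functions $c_j$ of polynomial growth, with $c_0(\lambda)=\mathbb Ee^{\mathrm i\langle\lambda,X_1\rangle}$, such that for every $N\ge1$,*

$$
\Big|\varphi_n(\lambda)-\sum_{j<N}\delta^jc_j(\lambda)\Big|\le C_N\delta^N(1+|\lambda|)^{4N}.
$$

*For the Euler scheme, $c_j=0$ for odd $j$.*

*Proof.* Let $P_t$ be the semigroup of the diffusion. Say that $u(t,x)$ has *level $k$* if, for all $l$ and $\alpha$,

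$$
|\partial_t^l\partial_x^\alpha u|\le C(1+|x|)^C(1+|\lambda|)^{k+2l+|\alpha|}\qquad\text{on }[0,1]\times\mathbb R^d.
$$

When the coefficients have bounded derivatives, the stochastic flow is smooth, and its derivatives of positive order have moments bounded uniformly in $x$ and $t\le1$ [11]. Hence $u_0=P_te^{\mathrm i\langle\lambda,\cdot\rangle}$ has level $0$. Likewise, $\int_0^tP_{t-s}F(s)\,ds$ has the same level as $F$.

Expand $\mathbb Ef(\Phi_Z(x,\delta))$ in powers of $\delta$, with coefficients $A_jf(x)$. Then $A_j$ is a differential operator of order at most $j$, with polynomially growing coefficients. By Assumption 2, $A_1=0$ and $A_2$ is the generator of $P_t$.

Put $T_{2l}=\partial_t^l/l!$ and $T_{2l+1}=0$. For $j\ge1$, solve by Duhamel's formula

$$
(\partial_t-A_2)u_j=\sum_{i<j}(A_{j+2-i}-T_{j+2-i})u_i,\qquad u_j(0,\cdot)=0.
$$

By induction $u_j$ has level $3j$, because $3i+(j+2-i)\le3j$ for $i<j$.

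For $u=\sum_{j<N}\delta^ju_j$, these equations cancel all Taylor terms below order $\delta^{N+2}$ in the one-step error:

$$
|\mathbb Eu(t,\Phi_Z(x,\delta))-u(t+h,x)|\le C\delta^{N+2}(1+|x|)^C(1+|\lambda|)^{3N+1}.
$$

Summing along the scheme and using Lemma B.1 proves the claim with $c_j=u_j(1,x_0)$.

For the Euler scheme, symmetry gives $A_j=0$ for odd $j$. Induction then gives $u_j=0$ for odd $j$. ∎

*Proof of Theorem 4.1.*

**Step 1: the coefficients decay rapidly.** Fix $N$. For large $|\lambda|$, let $n=\lceil|\lambda|^{16}\rceil$ and $\delta=n^{-1/2}$. Apply Lemma E.1 and Theorem 3.1 with $l^2n$ steps, for $l=1,\dots,N$. This gives

$$
\Big|\sum_{j<N}l^{-j}\delta^jc_j(\lambda)\Big|\le C\delta^{N/2}.
$$

Inverting the Vandermonde matrix yields $|c_j(\lambda)|\le C\delta^{N/2-j}$. Since $N$ is arbitrary, each $c_j$ decays faster than any power.

Define $p_j$ by $c_j(\lambda)=\int e^{\mathrm i\langle\lambda,x\rangle}p_j(x)\,dx$, in the sense of Fourier inversion. Then $p_j$ and all its derivatives are bounded, and $p_0$ is the density of $X_1$.

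**Step 2: a uniform bound in frequency.** For all $N,R,D$,

$$
\Big|\varphi_n(\lambda)-\sum_{j<N}\delta^jc_j(\lambda)\Big|\le C\delta^N(1+|\lambda|)^{-D}\qquad(|\lambda|\le n^R).
$$

For $|\lambda|\le\delta^{-1/8}$, use Lemma E.1 at a much larger order $N'$. Its remainder is $O(\delta^{N'/2})$, and Step 1 bounds the terms with $N\le j<N'$. For larger $|\lambda|$, use Theorem 3.1 and Step 1.

**Step 3: the mollified density.** Let $\chi\ge0$ be smooth, supported in the open unit ball, with integral one. Put $\eta=n^{-R}$, $\chi_\eta=\eta^{-d}\chi(\cdot/\eta)$ and $\bar p_\eta(x)=\mathbb E\chi_\eta(x-\bar X_n)$.

Apply Fourier inversion. Use Step 2 for $|\lambda|\le n^{R+1}$ and the rapid decay of $\widehat\chi(\eta\lambda)$ beyond. For every $N$ this gives

$$
\sup_x\Big|\bar p_\eta(x)-\sum_{j<N}\delta^j(\chi_\eta*p_j)(x)\Big|\le C\delta^N.\tag{E.1}
$$

If $R\ge N$, we may replace $\chi_\eta*p_j$ by $p_j$.

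For large $|x|$, take $n=\lceil|x|\rceil$ and $R=N$. The scheme has bounded moments of all orders, so $\bar p_\eta(x)=O(\delta^N)$ with each of the step numbers $l^2n$, $l\le N$. The Vandermonde argument of Step 1 shows that $p_j$ decays faster than any power. Since all its derivatives are bounded, interpolation shows that $p_j$ is a Schwartz function.

**Step 4: removing the mollifier.** Increasing $R$ only strengthens the theorem, so assume $R\ge N$. Integrate (E.1), taken at order $N+2d$, over $|x|\le n$. Outside this ball all terms have mass $O(\delta^N)$. Also $\|\chi_\eta*p_j-p_j\|_{L^1}=O(\eta)$. Hence

$$
\Big\|\bar p_\eta-\sum_{j<N}\delta^jp_j\Big\|_{L^1}\le C\delta^N.
$$

Let $f^+(x)$ and $f^-(x)$ be the supremum and infimum of $f$ on $B(x,\eta)$. Then

$$
\int f^-\bar p_\eta\le\mathbb Ef(\bar X_n)\le\int f^+\bar p_\eta .
$$

Since $|f^\pm-f|\le\omega_f(\cdot,\eta)$ and the $p_j$ are Schwartz functions, the theorem follows. ∎

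*Proof of Corollary 4.2.* For convex $A$ and $\eta\le1\le\varrho$, the $\eta$-neighbourhood of $\partial A$ meets $B(0,\varrho)$ in volume at most $C_d\eta\varrho^{d-1}$. For $f=\mathbf 1_A$ and $R>d$, the last term in Theorem 4.1 is therefore $O(n^{-R})$. Take $R$ large.

For balls, apply the first statement at an order $N'\ge N+2Rd$. The terms with $N\le j<N'$ and the remainder are all $O(h^{N/2}\eta^d)$. ∎

*Proof of Corollary 4.3.* Apply Theorem 4.1 to $f\in C_c^\infty$. The hypothesis forces $\int fp_j=0$ for $0<j<s$, so these $p_j$ vanish. Corollary 4.2 gives the first claim. For the Euler scheme, $p_1=p_3=0$, and the extrapolation cancels the term $h\int_Ap_2$. ∎

## F Proof of Theorem 4.4

**Step 1: construction of $\phi$.** This is the usual analyticity argument for orbits [14]. Put $E_x=\mathfrak g_2(x)$. By hypothesis, $E_{x_0}$ is a hyperplane transverse to $V_1(x_0)$. Choose $\mu_0$ with $V_0(x_0)-\mu_0V_1(x_0)\in E_{x_0}$.

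For $V,U\in\mathfrak g$, the curve $s\mapsto(e^{sV})^*U(x)$ is analytic. Its derivatives of positive order at zero are iterated brackets, so they lie in $E_x$. Hence $(e^{sV})^*U(x)-U(x)\in E_x$. The flows of elements of $\mathfrak g$ therefore preserve the spaces $E_x$, and preserve each element of $\mathfrak g$ modulo these spaces.

Since $\mathfrak g(x_0)=\mathbb R^d$, compositions of these flows reach a neighbourhood of $x_0$. On that neighbourhood, $E_x$ is a hyperplane transverse to $V_1$ and contains $V_0-\mu_0V_1$.

Let $\alpha$ be the one-form with kernel $E_x$ and $\alpha(V_1)=1$. Then $\alpha(V)$ is constant for every $V\in\mathfrak g$, so

$$
d\alpha(V,U)=V\alpha(U)-U\alpha(V)-\alpha([V,U])=0 .
$$

Thus $\alpha=d\phi$ near the closure of a small ball $O\ni x_0$, with $V_1\phi=1$ and $V_0\phi=\mu_0$.

**Step 2: concentration near a lattice.** Uniformly for $x\in O$, Taylor's formula gives

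$$
\phi\big(x\pm\delta V_1(x)+\delta^2b(x)\big)=\phi(x)\pm\delta+\mu_0\delta^2\pm\delta^3e(x)+O(\delta^4),
$$

with $e$ bounded. Here the coefficient of $\delta^2$ is $V_0\phi+\frac12V_1^2\phi=\mu_0$. Let $\xi_1,\dots,\xi_n$ be the signs. On the event $\mathcal E$ that the scheme stays in $O$,

$$
\phi(\bar X_n)=\phi(x_0)+\mu_0T+\delta\sum_{k=1}^n\xi_k+\delta^2\big(\mathcal M+O(1)\big),
$$

where $\mathcal M=\delta\sum_{k<n}(e\mathbf 1_O)(\bar X_k)\xi_{k+1}$ satisfies $\mathbb E\mathcal M^2\le C$.

The diffusion stays in $O$ during $[0,T]$ with positive probability when $T$ is small. When $d=1$ this holds for every $T$, since $V_1\ne0$ on $\overline O$. The interpolated scheme converges in law to the diffusion on $C[0,T]$ [20, Chapter 11]. Hence $\liminf_n\mathbb P(\mathcal E)>0$.

By Chebyshev's inequality, with probability at least $c$ we have $\bar X_n\in O$, and $\phi(\bar X_n)$ lies in one of $O(\delta^{-1})$ deterministic intervals of length $O(\delta^2)$. One of these intervals therefore has probability at least $c\delta$.

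By Hörmander's theorem [17, Theorem 2.3.3], $X_T$ has a smooth density, which is bounded on $\overline O$. Since $\nabla\phi\ne0$ there, the corresponding probability for $X_T$ is $O(\delta^2)$. The difference is at least $c\delta$ for large $n$, which proves the theorem. ∎
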